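# Bogomolov's freeness conjecture for surfaces in positive characteristic

Claude

*Autonomous unpublished manuscript*

## Introduction

Fix a prime $\ell$. For a field $K$ of characteristic $\ne\ell$ containing $\mu_{\ell^\infty}$, write $K^\ell$ for its maximal pro-$\ell$ extension and $G^\ell_K=\mathrm{Gal}(K^\ell|K)$. Commutator subgroups are always closed.

Bogomolov made two predictions about $G_K^\ell$ when $K|k$ is a function field with $\mathrm{td}(K|k)>1$ and $k$ algebraically closed. The first is that the group determines the field [Bo1]. Over $\overline{\mathbb F}_p$ this is due to Pop [P1], [P2] and Bogomolov–Tschinkel [B–T]; arbitrary $k$ is treated in [OA]. The second describes the group itself: *its commutator subgroup should be a free pro-$\ell$ group* [Bo2], [Po1]. We prove this freeness conjecture for all surfaces in positive characteristic.

**Theorem.** *Let $K$ be any field of characteristic $p>0$, $p\neq\ell$, containing $\mu_{\ell^\infty}$. If $\mathrm{cd}\,G^\ell_K\le d$ for an integer $d\ge2$, then*
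$$\mathrm{cd}\,[G^\ell_K,G^\ell_K]\le d-1 .$$
*In particular, let $K|k$ be a function field of transcendence degree $d>1$ over an arbitrary algebraically closed field of characteristic $p$.*

(1) *If $d=2$, then $[G^\ell_K,G^\ell_K]$ is a free pro-$\ell$ group.*

(2) *For every $d$, the $(d-1)$-st derived subgroup of $G_K^\ell$ is a free pro-$\ell$ group.*

**Remarks.**

1) The conjecture, in Positselski's form for general fields, is known for local and global fields [Po2]. It is known for fraction fields of two-dimensional strictly henselian rings such as $k[[x,y]]$, see [C–O–P], [Ha]. It is also known when $G^\ell_K$ is finitely generated, by Quadrelli–Weigel [Q–W] and Pstrągowski's proof of the Elementary Type Conjecture [Ps]. None of these results covers a function field with $\mathrm{td}(K|k)>1$.

2) For $d=2$ the Theorem has a concrete consequence. Let $K\subset K'\subset K^\ell$. Then every Brauer class of $K'$ of $\ell$-power order is split by $\ell$-power roots of elements *of $K$*.

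3) The full conjecture is not proved here. For $d\ge3$ we lower the cohomological dimension by one only, and we prove nothing in characteristic zero. The characteristic enters at a single point, Lemma 2.4 (2).

*Outline of the proof.* If the Theorem fails, a top-degree homology class of the commutator subgroup has a non-zero leading term. This is a $\mathbb Z_\ell$-valued function $\varphi_a(\alpha)$, polynomial in $a\in K^\times$ and linear in $\alpha\in \mathrm K^{\rm M}_d(K)$, which satisfies a cocycle condition. Modulo any power $N$ of $\ell$, each $\alpha$ is a norm from $K(a^{1/N})$. We view that field as a $K$-vector space and use Chern classes to lift $a^n\otimes\alpha$ to a complex built from multiple polylogarithms. Frobenius shows that this complex is exact in degrees $\ge2$, up to torsion bounded independently of $N$. Letting $N$ grow gives $\varphi=0$.

Several ingredients have earlier sources. Positselski related the conjecture to the Koszul complex of Milnor K-theory [Po1]. The exactness statement is modelled on Goncharov's freeness conjecture [G1]. Polylogarithms with a string of initial zeros, together with a Vandermonde separation of weights, were used by Charlton–Gangl–Radchenko–Rudenko [C–G–R–R]. Computing Chern classes on complements of hyperplanes goes back to [B–M–S]; see also [Hn].

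*Plan of the paper.* Section 1 produces the leading term. Section 2 sets up the polylogarithms, Section 3 proves exactness, and Section 4 constructs the Chern classes. Section 5 combines these.

Throughout, $K$ has characteristic $p\ne\ell$, $p>0$, and contains $\mu_{\ell^\infty}$; in particular it is infinite. We fix $\mathbb Z_\ell(1)\cong\mathbb Z_\ell$, and $N$ denotes a power of $\ell$.

## 1. Leading terms

Put $G=G^\ell_K$, $H=[G,G]$ and $V=K^\times/\text{torsion}$. The torsion of $K^\times$ is $\ell$-divisible, so $V/N=K^\times/N$ and $G/H=\mathrm{Hom}(V,\mathbb Z_\ell)$.

**Fact 1.1** (Rost–Voevodsky [V]). For $K\subset K'\subset K^\ell$ one has $\mathrm K^{\rm M}_*(K')/N\cong H^*(G^\ell_{K'},\mathbb Z/N)$, and norms correspond to corestrictions. Hence the groups $H^j(G^\ell_{K'},\mathbb Q_\ell/\mathbb Z_\ell)$ are divisible, and $H_j(G,\mathbb Z_\ell)=\mathrm{Hom}(\mathrm K^{\rm M}_j(K),\mathbb Z_\ell)$.

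**Definition 1.2.** A *leading form of type $(n,d)$* is a homomorphism $\varphi:\mathrm{Sym}^nV\otimes \mathrm K^{\rm M}_d(K)\to\mathbb Z_\ell$ such that
$$\sum_{i=0}^n\varphi\big(b_0\cdots\widehat{b_i}\cdots b_n\otimes\{b_i\}\beta\big)=0\qquad\big(b_i\in K^\times,\ \beta\in \mathrm K^{\rm M}_{d-1}(K)\big).\tag{1.1}$$
We write $\varphi_a(\alpha)=\varphi(a^n\otimes\alpha)$, the power being taken in $\mathrm{Sym}\,V$.

Since $\mathbb Z_\ell$ is torsion free, the $\varphi_a$ determine $\varphi$ by polarization. For the same reason, $\varphi_a$ vanishes on $\{a\}\mathrm K^{\rm M}_{d-1}(K)$.

**Proposition 1.3.** *Suppose that $\mathrm{cd}\,G\le d$, and that all leading forms of type $(n,d)$ vanish, for all $n\ge0$. Then $\mathrm{cd}\,H\le d-1$.*

*Proof.* Let $\Lambda=\mathbb Z_\ell[[G/H]]$, and let $J^n$ be the closed powers of its augmentation ideal. As $G/H$ is a product of copies of $\mathbb Z_\ell$, we have $\bigcap J^n=0$, and $J^n/J^{n+1}$ is the completed $n$-th symmetric power of $G/H$. An element $f\in\mathrm{Sym}^nV$ is a polynomial function on $G/H$, hence a continuous linear form on $\Lambda$. These forms vanish on $J^{n+1}$ and embed $J^n/J^{n+1}$ in a product of copies of $\mathbb Z_\ell$.

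On compact modules, $H_d(G,-)$ is left exact and commutes with inverse limits. Suppose that $0\neq x\in H_d(H,\mathbb Z_\ell)=H_d(G,\Lambda)$. There is then a largest $n$ with $x\in H_d(G,J^n)$, and
$$\varphi(f\otimes\alpha)=\langle\alpha,f_*x\rangle$$
is not identically zero.

Let $F=b_0\cdots b_n$ and $F_i=b_0\cdots\widehat{b_i}\cdots b_n$. Polynomials of degree $<n$ vanish on $J^n$, so
$$F(gu)-F(u)=\sum_i b_i(g)F_i(u)\qquad(g\in G,\ u\in J^n).$$
Thus $\sum b_i\otimes F_i$ is zero in $H^1(G,\mathrm{Hom}_{\rm cont}(J^n,\mathbb Z/N))$. Multiplying by $\beta$ and pairing with $x$ gives (1.1) modulo every $N$. So $\varphi$ is a non-zero leading form, a contradiction.

Therefore $H^d(H,\mathbb Q_\ell/\mathbb Z_\ell)=0$. Since $H^{d-1}(H,\mathbb Q_\ell/\mathbb Z_\ell)$ is divisible, $H^d(H,\mathbb Z/\ell)=0$. ∎

## 2. Symbols of multiple polylogarithms

### A) The Lie coalgebra

For an integral $K$-algebra $R$, put $V(R)=R^\times/\text{torsion}$, written additively. The tensor space on $V(R)\otimes\mathbb Q$ is a Hopf algebra for the shuffle product and deconcatenation. We call its grading the *weight*.

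Call $a_0,\dots,a_{m+1}\in R$ *admissible* if each difference $a_i-a_j$, except possibly $a_0-a_{m+1}$, is zero or a unit. Let $[a,b]\in V(R)$ be the class of $a-b$, with $[a,a]=0$. Define $I(a_0;\,;a_1)=1$ and
$$I(a_0;a_1,\dots,a_m;a_{m+1})=\sum_{i=1}^m I(a_0;a_1,\dots,\widehat{a_i},\dots,a_m;a_{m+1})\otimes\big([a_i,a_{i+1}]-[a_i,a_{i-1}]\big).\tag{2.1}$$

**Fact 2.1.** These tensors are the symbols of iterated integrals. They satisfy Goncharov's identities [G2], [G3]:

* the shuffle product formula in the middle arguments;
* $I(a;w;a)=0$ for non-empty $w$;
* path composition, $I(a;w;b)=\sum_{w=w'w''}I(a;w';c)\,I(c;w'';b)$;
* the coproduct formula, which modulo products gives the cobracket
$$\delta I(a_0;a_1,\dots,a_m;a_{m+1})=\sum_{i<j}I(a_0;a_1,\dots,a_i,a_j,\dots,a_m;a_{m+1})\wedge I(a_i;a_{i+1},\dots,a_{j-1};a_j).\tag{2.2}$$

In (2.2) the sum runs over the terms in which both factors have positive weight. We call them the *outer* and the *inner* factor.

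These identities hold for any symmetric function $[\ ,\ ]$ vanishing on the diagonal. Indeed, they hold when the distinct points are independent complex variables, and then the $\log(a-b)$ are linearly independent.

**Remark 2.2.** Let $I'$ be defined by (2.1) with arbitrary diagonal values $[a,a]$. Then
$$I'(a;w;b)=\sum_{w=a^iw'b^j}\frac{(-[a,a])^i}{i!}\;I(a;w';b)\;\frac{[b,b]^j}{j!}.$$
Both sides satisfy the same recursion, since the terms of (2.1) telescope along a run of equal entries. So only the diagonal values at the two end points matter, and in weight $\ge2$ they contribute only products.

Adding a constant to all values $[a,b]$, including the diagonal ones, does not change (2.1). Hence, in weight $\ge2$ and modulo products, $I$ is invariant under affine substitutions $a_i\mapsto ua_i+v$ with $u\in R^\times$.

**Definition 2.3.** Inside the space of tensors modulo products, let $\mathcal L_1(R)=V(R)$. For $m\ge2$, let $\mathcal L_m(R)$ be the *subgroup* generated by the $I$'s of weight $m$.

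By (2.2), $\mathcal L(R)$ is a torsion free Lie coalgebra over $\mathbb Z$, functorial in $R$. It lies in a cofree Lie coalgebra over $\mathbb Q$, so $\delta$ is injective in weight $\ge2$. Let
$$\mathcal C(R)=\textstyle\bigwedge^*\mathcal L(R)$$
be its Chevalley–Eilenberg algebra, graded by degree and by weight.

By (2.1), $\delta\mathcal L_2(R)$ consists of sums of elements $\pm\,u\wedge(1-u)$, with $u$ and $1-u$ units. So killing $\mathcal L_{\ge2}$ defines a morphism of differential graded algebras
$$\mathcal C(K)/N\longrightarrow \mathrm K^{\rm M}_*(K)/N,\tag{2.3}$$
where the target has zero differential.

### B) Words

A *letter* is a pair $(x,a)$ with $x\in K^\times$ and $a$ a positive integer. For a non-empty word $w=(x_1,a_1)\cdots(x_r,a_r)$ put
$$r(w)=r,\qquad |w|=\sum a_i,\qquad z_i=(x_i\cdots x_r)^{-1}.$$
For $k\ge0$ define
$$L_k(w)=(-1)^r\,I(0;\,0^k,z_1,0^{a_1-1},\dots,z_r,0^{a_r-1};\,1),$$
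where $0^j$ is a string of $j$ zeros. This has weight $k+|w|$. Let $w^{(p)}$ be obtained from $w$ by replacing each $x_i$ by $x_i^p$.

**Lemma 2.4.** *The following hold in the Lie coalgebra $\mathcal L(K)/\mathcal L_1(K)$.*

(1) *Each $I$ is an integral combination of elements $L_k(w)$ with $k\ge1$.*

(2) $L_k(w^{(p)})=p^{k+|w|}L_k(w)$.

(3) *For non-empty words $u,v$, the sum of the $L_k(w)$ over all shuffles $w$ of $u$ and $v$ is an integral combination of elements $L_k(w')$ with $|w'|=|u|+|v|$ and $r(w')<r(u)+r(v)$.*

(4) *One has*
$$\delta L_k(w)=\sum_{w=w'w''}\ \sum_{k'+k''=k}L_{k''}(w'')\wedge L_{k'}(w')\;+\;E,$$
*where $w',w''$ are non-empty, and $E$ is an integral combination of terms $L_{k_1}(w_1)\wedge L_{k_2}(w_2)$ with $|w_1|+|w_2|<|w|$.*

*Proof.* To (1): By path composition,
$$I(a_0;a_1,\dots,a_m;a_{m+1})=I(a_1;a_1,\dots,a_m;a_{m+1})-I(a_1;a_1,\dots,a_m;a_0)$$
modulo products. Translate $a_1$ to $0$. A term whose end point becomes $0$ vanishes. In the other terms, scale the end point to $1$. Each is then $0$, or $\pm L_k(w)$ with $k\geq1$.

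To (2): Frobenius is an endomorphism of $K$, and it acts on $V$ as multiplication by $p$.

To (3): For independent variables $X_i$, the tensor $L_0(w)$ is the symbol of
$$\sum_{0<j_1<\dots<j_r}\ \prod_i X_i^{j_i}/j_i^{a_i},$$
see [G2]. Multiplying two such series gives
$$L_0(u)L_0(v)=L_0(u*v).\tag{2.4}$$
Here $*$ is the quasi-shuffle product, in which letters may merge by the rule $(x,a),(x',a')\mapsto(xx',a+a')$.

The tensors in (2.4) involve only the independent classes of the $X_i$ and of the $1-X_S$, where $X_S$ is a product of distinct variables. Send these to the class of $x_i$ and to $[1,x_S]$. This produces the tensors $I'$ of Remark 2.2, with diagonal value $0$ at the end points $0$ and $1$. So (2.4) holds for all arguments in $K^\times$.

The shuffle formula and $I(0;0;1)=0$ give the usual rule for removing initial zeros: $\sum_kL_k(w)\tau^k$ is obtained from $L_0(w)$ by the substitution
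$$(x,a)\longmapsto\sum_{j\ge0}\binom{-a}{j}\tau^j\,(x,a+j).$$
This substitution respects merging. Hence $L_k(u*v)=\sum_{k'+k''=k} L_{k'}(u)L_{k''}(v)$, which is zero modulo products.

To (4): Consider a term of (2.2). Suppose first that the inner factor starts before $z_1$, and thus at a zero. The term vanishes if the inner factor ends at a zero, at $z_1$, or at the final point $1$. If it ends at $z_{s+1}$ with $0<s<r$, rescaling gives a term of the displayed sum, with $w'$ formed by the first $s$ letters.

Suppose next that the inner factor starts at or after $z_1$, and has weight $m$. The outer factor is then $\pm L_k(w_1)$ with $|w_1|=|w|-m$. By (1), the inner factor is a combination of elements $L_{k_2}(w_2)$ with $|w_2|<m$. ∎

## 3. Freeness up to bounded torsion

### A) Compact Lie algebras

A *compact Lie algebra* will mean a positively graded Lie algebra over $\mathbb Z_\ell$ with continuous bracket, whose components are products of copies of $\mathbb Z_\ell$. Homology is formed with completed exterior powers. Such an algebra is *free* if it is, degree by degree, the inverse limit of the free Lie algebras on the finite subsets of a graded set.

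**Fact 3.1.** Let $\mathfrak F$ be a free compact Lie algebra.

1) A closed graded subalgebra of $\mathfrak F/\ell$ has $H_j=0$ for $j\ge2$.

Indeed, it is the inverse limit of its images in finitely generated free Lie algebras. These images are free by the Shirshov–Witt theorem [Re].

2) A closed graded subalgebra $\mathfrak f\subset\mathfrak F$ with $\mathfrak F/\mathfrak f$ torsion free is free.

Indeed, $H_2(\mathfrak f/\ell)=0$ by 1). Lifting a topological basis of $H_1(\mathfrak f/\ell)$ gives a map from a free algebra to $\mathfrak f$ which is bijective modulo $\ell$, hence bijective.

### B) Exactness

Put $\overline{\mathcal C}=\bigwedge^*(\mathcal L(K)/\mathcal L_1(K))$.

**Proposition 3.2.** *For each $n$ there is a non-zero integer which kills $H^j(\overline{\mathcal C}/N)$ in weights $\le n$, for all $j\ge2$ and all $N$.*

*Proof.* Let $\mathfrak h_m=\mathrm{Hom}(\mathcal L_m(K),\mathbb Z_\ell)$ for $m\ge2$. With $[g,h]=-(g\wedge h)\circ\delta$, these form a compact Lie algebra $\mathfrak h$. The group $H^j(\overline{\mathcal C}/N)$ is dual to $H_j(\mathfrak h/N)$. We compare $\mathfrak h$ with a subalgebra of a free Lie algebra.

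*Step 1: A free Lie algebra graded by weight.* Let
$$A_r=\prod_{r(w)=r}\mathbb Z_\ell X_w .$$
Give $A=\bigoplus_r A_r$ the concatenation product, and $A\otimes\mathbb Q$ the supremum norm. Let $\mathfrak A\subset A$ be the free compact Lie algebra on the letters. The formula $(Tf)_w=f_{w^{(p)}}$ defines a continuous algebra endomorphism $T$ of $A$ which preserves $\mathfrak A$.

Let $\mathfrak f_r\subset\mathfrak A_r$ be the kernel of $\prod_{m=r}^{nr}(T-p^m)$. Then
$$\mathfrak f_r\otimes\mathbb Q=\bigoplus_{m=r}^{nr}\mathfrak f_{r,m},\qquad T=p^m\ \text{ on }\mathfrak f_{r,m},$$
and the projectors are polynomials in $T$. Hence $\mathfrak f=\bigoplus\mathfrak f_r$ is a subalgebra. It is free by Fact 3.1.

Let $E_r$ be the part of length $r$ of its abelianization, and let $E_{r,m}\subset E_r$ be the kernel of $T-p^m$. Lift $E_{r,m}$ continuously to $\mathfrak f_{r,m}$, by a section followed by the projector. Let $\mathfrak F$ be the free compact Lie algebra on $\bigoplus E_{r,m}$. The resulting map $\mathfrak F\otimes\mathbb Q\to\mathfrak f\otimes\mathbb Q$ is bijective on the quotients of the lower central series, hence bijective.

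Grade $\mathfrak F$ by $m$. Then $\mathfrak F_m$ is a lattice in $\bigoplus_{r\le m}\mathfrak f_{r,m}$, commensurable with the unit ball. Here *commensurable* means that each contains a non-zero integer multiple of the other.

*Step 2: An approximate embedding.* Let $\lambda$ be a power of $\ell$, to be chosen later. Put $c(w)=(n+1)|w|+r(w)$, which is additive under concatenation. For $g\in\mathfrak h_m\otimes\mathbb Q$ with $m\le n$, set
$$\rho(g)=\sum_{|w|\le m}\lambda^{c(w)}\,g\big(L_{m-|w|}(w)\big)\,X_w .$$
The four parts of Lemma 2.4 give, in order:

(a) $\rho$ is injective, and $\{g:\|\rho g\|\le1\}$ is commensurable with $\mathfrak h_m$.

(b) $T\rho(g)=p^m\rho(g)$.

(c) For non-empty $u,v$, the sum of the coefficients of $\rho(g)$ over the shuffles of $u$ and $v$ has absolute value $\le|\lambda|\,\|\rho g\|$.

(d) $\|\rho[g,h]-[\rho g,\rho h]\|\le|\lambda|\,\|\rho g\|\,\|\rho h\|$, if the total weight is $\le n$.

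For (c), note that merging letters lowers $c$. For (d), note that $|w_1|+|w_2|<|w|\le n$ implies $c(w_1)+c(w_2)<c(w)$.

Let $\pi\in\mathbb Q[S_r]$ be the Dynkin projector of $A_r\otimes\mathbb Q$ onto its Lie elements. It commutes with $T$. By Ree's theorem [Re], the Lie elements are the common kernel of the shuffle operators in $\mathbb Q[S_r]$. As this algebra is semisimple, $1-\pi$ lies in the left ideal generated by those operators. So (c) gives
$$\|\rho g-\pi\rho g\|\le C|\lambda|\,\|\rho g\|,$$
with $C$ depending only on $n$.

Put $\rho'=\pi\rho$. By (b), it maps $\mathfrak h_m\otimes\mathbb Q$ to $\mathfrak F_m\otimes\mathbb Q$. For small $|\lambda|$ we have $\|\rho'g\|=\|\rho g\|$, and (d) gives
$$\|\rho'[g,h]-[\rho'g,\rho'h]\|\le C'|\lambda|\,\|\rho'g\|\,\|\rho'h\|.$$
Neither $C'$ nor the lattices $\mathfrak F_m$ depend on $\lambda$. We may therefore fix $\lambda$ so that, in total weight $\le n$,
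$$\rho'[g,h]-[\rho'g,\rho'h]\in\ell\,\mathfrak F\qquad\text{whenever }\rho'g,\ \rho'h\in\mathfrak F.\tag{3.1}$$

*Step 3: Conclusion.* For $m\le n$ let $\mathfrak h^0_m=\rho'^{-1}(\mathfrak F_m)$. By (a), this is a compact lattice commensurable with $\mathfrak h_m$. By (3.1), $\mathfrak h^0=\bigoplus_{m\le n}\mathfrak h^0_m$ is a Lie subalgebra of $(\mathfrak h/\mathfrak h_{>n})\otimes\mathbb Q$, and $\rho'$ induces an injective homomorphism of Lie algebras
$$\mathfrak h^0/\ell\hookrightarrow\mathfrak F/(\ell\mathfrak F+\mathfrak F_{>n}).$$
Apply Fact 3.1 to the preimage of its image in $\mathfrak F/\ell$. We get $H_j(\mathfrak h^0/\ell)=0$ in weights $\le n$, for $j\ge2$. By dévissage the same holds modulo $N$.

Choose $e$ so that $g\mapsto\ell^{em}g$, in weight $m$, defines homomorphisms
$$\mathfrak h/\mathfrak h_{>n}\to\mathfrak h^0\to\mathfrak h/\mathfrak h_{>n}.$$
Their composite acts as $\ell^{2em}$ on homology of weight $m$. So $\ell^{2en}$ has the required property. ∎

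Now give $\mathrm{Sym}\,V\otimes\mathcal C(K)$ the differential which extends $\delta$ and sends $v\in\mathrm{Sym}^1V$ to $v\in\mathcal L_1(K)$. Here $\mathrm{Sym}^1V$ has degree $0$ and weight $1$.

**Corollary 3.3.** *For each $n$ there is an integer $C_n\neq0$ which kills $H^j\big((\mathrm{Sym}\,V\otimes\mathcal C(K))/N\big)$ in weight $n$, for all $j\ge2$ and all $N$.*

*Proof.* Filter by the total weight of the factors from $\mathcal L_{\ge2}(K)$. The associated graded complex is $\Omega\otimes\overline{\mathcal C}$, where $\Omega=\mathrm{Sym}\,V\otimes\bigwedge^*V$ is the de Rham complex. On the part of $\Omega$ of weight $i>0$, multiplication by $i$ is null-homotopic, by Euler's formula. The part of weight $0$ is covered by Proposition 3.2. ∎

## 4. Chern classes with polylogarithmic coefficients

### A) Complements of hyperplanes

For an affine variety $U$ we write $\mathcal L(U)=\mathcal L(\mathcal O(U))$, and likewise $V(U)$ and $\mathcal C(U)$.

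**Definition 4.1.** *Good* open subsets of affine spaces are defined inductively. The point $\mathbb A^0$ is good. Let $B\subset\mathbb A^s$ be good. Let $f_1,\dots,f_k,g$, with $k\geq0$, be affine linear functions whose pairwise differences are units on $B$. Then
$$U=\{(b,X)\in B\times\mathbb A^1:\ X\ne f_i(b)\text{ for all }i\}$$
is good.

Here $X=g$ is a section of $U\to B$. Also $V(U)=V(B)\oplus\mathbb Z^k$, where $\mathbb Z^k$ has the basis $e_i=[X,f_i]$.

**Lemma 4.2.** *Let $\mathcal F$ be the graded dual of the free Lie ring on $k$ generators. The projection $V(U)\to\mathbb Z^k$ induces an exact sequence*
$$0\to\mathcal L(B)\to\mathcal L(U)\to\mathcal F\to0 .$$

*Proof.* The group $\mathcal F$ is the image of the integral tensors on $\mathbb Z^k$ modulo products. The element $I(g;f_{i_1},\dots,f_{i_m};X)$ maps to $e_{i_1}\otimes\dots\otimes e_{i_m}$, so the right-hand map is onto.

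Exactness in the middle is clear in weight $1$. Let $\eta$ be an element of the kernel of weight $m\ge2$, and assume exactness in lower weights. Then $\delta\eta$ vanishes in $\bigwedge^2\mathcal F$, so it has a well-defined image $\theta\in\mathcal L(B)\otimes\mathcal F$. From $\delta^2\eta=0$ we get $(1\otimes\delta)\theta=0$. As $\delta$ is injective on $\mathcal F_{\ge2}$, it follows that
$$\delta\eta=\sum_i\eta_i\wedge e_i+\omega,\qquad\eta_i\in\mathcal L_{m-1}(B),\quad\omega\in\textstyle\bigwedge^2\mathcal L(B).$$

Applying $\delta$ again gives $\delta\eta_i=0$. So $\eta_i=0$ if $m>2$. If $m=2$, then $\delta\eta$ vanishes in $\mathrm K^{\rm M}_2(K(U))\otimes\mathbb Q$, and the tame symbol along $X=f_i$ again gives $\eta_i=0$.

Let $\eta'\in\mathcal L(B)$ be the restriction of $\eta$ to the section $X=g$. Then $\delta\eta'=\omega=\delta\eta$, whence $\eta=\eta'$. ∎

Put $\mathcal G(U)=\bigwedge^*(\mathcal L(U)/\mathcal L(K))$. As in (2.3), Kummer classes define a morphism
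$$\mathcal G(U)/N\to H^*_{\text{ét}}(U_{\bar K},\mathbb Z/N).$$

**Corollary 4.3.** *For good $U$ this morphism is a quasi-isomorphism.*

*Proof.* Filter $\mathcal G(U)$ by the ideals generated by the elements of $\mathcal G(B)$ of weight $\ge s$. By Lemma 4.2, the associated graded complex is $\mathcal G(B)\otimes\bigwedge^*\mathcal F$. The cohomology of $\bigwedge^*\mathcal F$ is free on $1,e_1,\dots,e_k$. So these elements form a basis of $H^*(\mathcal G(U)/N)$ over $H^*(\mathcal G(B)/N)$. The Gysin sequence gives the same statement in étale cohomology. Conclude by induction on the dimension. ∎

### B) Projective spaces

Let $P$ be a projective space over $K$. Give it the topology generated by the complements of $K$-rational hyperplanes. This is a noetherian space.

The good open subsets of affine charts, in arbitrary linear coordinates, form a basis. To see this, let $z\in P$ lie outside finitely many given hyperplanes. Choose a $K$-point $x$ outside them, in the smallest $K$-linear subspace containing $z$. Any basic open set containing $x$ then contains $z$.

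In an affine chart around $x$, choose a general direction for the last coordinate $X$. The given hyperplanes become graphs $X=f_i$, and they meet the vertical line through $x$ in distinct points. Take $g=X(x)$. By induction, the projection of $x$ has a good neighbourhood $B$ on which all $f_i-f_j$ and $g-f_i$ are units. This gives the required $U$.

Let $V_P$, $\mathcal C_P$ and $\mathcal G_P$ be the sheaves associated with $V(U)$, $\mathcal C(U)$ and $\mathcal G(U)$. The bundle $\mathcal O(1)$ has a class in $H^1(P,V_P)$. It gives a class $\xi$ of degree $2$ and weight $1$ in the hypercohomology of $\mathcal C_P$ and of $\mathcal G_P$.

**Lemma 4.4.** $H^*(P,\mathcal G_P/N)=(\mathbb Z/N)[\xi]/(\xi^{\dim P+1})$.

*Proof.* Let $\mathcal H^j$ be the Zariski sheaf associated with $H^j_{\text{ét}}(-,\mathbb Z/N)$. Its cohomology satisfies homotopy invariance, localization and the projective bundle formula [B–O], [Ro].

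For an affine complement of hyperplanes $U$, one has $H^i(U_{\bar K},\mathcal H^j)=0$ for $i>0$. This follows by induction on the dimension and on the number of hyperplanes, using homotopy invariance and localization. Hence $H^0(U_{\bar K},\mathcal H^j)=H^j_{\text{ét}}(U_{\bar K},\mathbb Z/N)$.

By Corollary 4.3, $\mathcal G_P/N$ is therefore multiplicatively quasi-isomorphic to the derived direct image of $\bigoplus_j\mathcal H^j[-j]$ from the Zariski topology of $P_{\bar K}$. The projective bundle formula now gives the claim. ∎

### C) Lifting norms

Let $a\in K^\times$ not be an $\ell$-th power. Then $a$ is non-zero in $V$. Moreover $K_N=K(t)$, with $t^N=a$, is a field of degree $N$ over $K$.

Write $\mathcal C(K)[y]$ for $\mathcal C(K)$ with a polynomial variable $y$ of degree $0$ and weight $1$, whose differential is $a$. Define $\mathcal C_P[y]$ in the same way. The derivation $\partial=\partial/\partial y$ commutes with the differential.

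**Proposition 4.5.** *Let $n\ge0$ and $z_1,\dots,z_d\in K_N^\times$. There is a cocycle $\gamma=\sum_{i=0}^ny^i\gamma_i$ in $\mathcal C(K)[y]/N$, of degree $d$ and weight $n+d$, such that the image $\alpha'$ of $\gamma_n$ under (2.3) satisfies*
$$n!\,\alpha'\equiv\pm(n+d)!\;\mathrm{Nm}_{K_N|K}\{z_1,\dots,z_d\}\pmod{N,\ \{a\}\mathrm K^{\rm M}_{d-1}(K)}.$$

*Proof.* Let $Q=\mathbb Z^d\times\mathbb Z$ act on the $K$-vector space $K_N$ through multiplication by $z_1,\dots,z_d,t$. On the associated projective space $P$, this action factors through $\bar Q=\mathbb Z^d\times\mathbb Z/N$. Consider the graded commutative rings
$$\mathbf H=H^*_{\bar Q}(P,\mathcal C_P[y]/N),\qquad\mathbf H_0=H^*(\bar Q,\mathcal C(K)[y]/N),$$
where $\bar Q$ acts trivially on $\mathcal C(K)[y]$.

*Step 1: The class $\xi$.* The bundle $\mathcal O(1)$ is $Q$-equivariant, and the kernel of $Q\to\bar Q$ acts on it by powers of $a$. So it defines a class in $H^1_{\bar Q}(P,V_P/\mathbb Za)$. The part of $\mathcal C_P[y]$ of weight $1$ is
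$$[\mathbb Zy\to V_P]\simeq(V_P/\mathbb Za)[-1].$$
We obtain a class $\xi\in\mathbf H$ of degree $2$ and weight $1$.

The class $e=\partial\xi$ is given by the boundary map of $0\to\mathbb Z\to V_P\to V_P/\mathbb Za\to0$. Up to sign it is therefore the image of the class of the extension $0\to\mathbb Z\to Q\to\bar Q\to0$. So it comes from a generator of $H^2(\mathbb Z/N,\mathbb Z)$, and $\partial e=0$.

*Step 2: $\mathbf H$ is free over $\mathbf H_0$ on $1,\xi,\dots,\xi^{N-1}$.* These classes define a morphism
$$\bigoplus_{i<N}(\mathcal C(K)[y]/N)[-2i]\longrightarrow R\Gamma(P,\mathcal C_P[y]/N)$$
in the derived category of $\bar Q$-modules. To check that it is an isomorphism, we may forget the action. It is then given by multiplication with Čech cocycles representing the $\xi^i$.

Filter by the ideals generated by the elements of $\mathcal C(K)[y]$ of weight $\ge s$. This filtration is finite in each weight. A $K$-point of $U$ splits $\mathcal L(K)\to\mathcal L(U)$, so the graded sheaf of $\mathcal C_P[y]$ is $\mathcal C(K)[y]\otimes\mathcal G_P$. The terms of $\mathcal C(K)[y]/N$ are free over $\mathbb Z/N$, and cohomology on $P$ commutes with direct sums. So the morphism is an isomorphism on graded pieces, by Lemma 4.4.

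*Step 3: The cocycle.* By Step 2, there is a unique monic $f\in\mathbf H_0[X]$ of degree $N$ with $f(\xi)=0$. Let $s_m\in\mathbf H_0$ be the $m$-th power sum of its roots, defined by Newton's integral polynomial in the coefficients. It has degree $2m$ and weight $m$.

Apply $\partial$ to $f(\xi)=0$. The polynomial $\partial f+ef'$ has degree $<N$ and vanishes at $\xi$, so it is zero. Thus $\partial$ acts on the coefficients as the infinitesimal translation of all roots by $e$. It follows that $\partial s_m=m\,e\,s_{m-1}$, and so
$$\partial^ns_{n+d}=\frac{(n+d)!}{d!}\,e^ns_d.\tag{4.1}$$

Let $\vartheta\in H_d(\mathbb Z^d,\mathbb Z)$ be the fundamental class. Choose $\kappa\in H_{2n}(\mathbb Z/N,\mathbb Z/N)$ with $\langle e^n,\kappa\rangle=1$. Let $\gamma$ be a cocycle representing the slant product $s_{n+d}/(\vartheta\times\kappa)$.

It has degree $d$ and weight $n+d$. Elements of degree $d$ in $\mathcal C(K)$ have weight $\ge d$. So $\gamma$ has degree $\le n$ in $y$, and $\partial^n\gamma=n!\,\gamma_n$.

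Extend (2.3) by $y\mapsto0$ to a morphism of complexes into $\mathrm K^{\rm M}_*(K)/(N,\{a\})$. Then (4.1) gives
$$n!\,\alpha'=\frac{(n+d)!}{d!}\,\sigma,$$
where $\sigma$ is the image of $(s_d|_{\mathbb Z^d})/\vartheta$.

*Step 4: One has $\sigma=\pm d!\,\mathrm{Nm}\{z_1,\dots,z_d\}$.* On $\mathbb Z^d$, Steps 1 and 2 apply without the variable $y$. Map $\mathcal C_P/N$ to the sheaves $\mathcal H^j$, now over $K$. The class $\xi$ goes to the equivariant first Chern class of $\mathcal O(1)$.

So the coefficients of $f$ go, up to sign, to the usual Chern classes of the representation $K_N$ in $H^i(\mathbb Z^d,\mathrm K^{\rm M}_i(K)/N)$, since these are defined by the same relation [Gi]. Their Newton class is additive. It defines a natural homomorphism, for finite complexes $Y$,
$$s_d:[Y,\mathbb Z\times BGL(K)^+]\to H^d(Y,\mathrm K^{\rm M}_d(K)/N).$$

For $Y=(S^1)^d$ the source is $\bigoplus_{S\subset\{1,\dots,d\}}\mathrm K_{|S|}(K)$. The summands with $S$ proper come from smaller tori, so $s_d$ depends only on the component in $\mathrm K_d(K)$.

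The flat line bundle with monodromies $x_1,\dots,x_d\in K^\times$ has component $\pm x_1\cdots x_d$ in $\mathrm K_d(K)$. Its class $s_d=\pm c_1^d$ takes the value $\pm d!\,\{x_1,\dots,x_d\}$ on $\vartheta$. These signs depend only on $d$.

Our representation is obtained by restriction of scalars from the line bundle over $K_N$ with monodromies $z_i$. So its component is Quillen's transfer of $\pm z_1\cdots z_d$. This is the image of the Milnor norm, because for a simple extension both transfers are determined by reciprocity on $\mathbb P^1_K$ [W, III.7, V.6]. Writing the Milnor norm as a sum of symbols proves Step 4, and with it the Proposition. ∎

## 5. Proof of the Theorem

Assume $\mathrm{cd}\,G\le d$ with $d\ge2$. By Proposition 1.3, we have to show that every leading form $\varphi$ of type $(n,d)$ vanishes.

For $n=0$ this is (1.1), so let $n\ge1$. We have $\varphi_{b^\ell}=\ell^n\varphi_b$. In particular $\varphi_a=0$ if $a$ is infinitely $\ell$-divisible. It therefore suffices to show $\varphi_a=0$ when $a$ is not an $\ell$-th power.

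Fix such an $a$. Take any $N$ and any $z_1,\dots,z_d\in K_N^\times$, and let $\gamma$ and $\alpha'$ be as in Proposition 4.5. Consider the morphisms of complexes
$$\mathcal C(K)[y]/N\longrightarrow(\mathrm{Sym}\,V\otimes\mathcal C(K))/N\longrightarrow\mathrm{Sym}\,V\otimes \mathrm K^{\rm M}_*(K)/N,$$
given by $y\mapsto a$ and by (2.3).

For $i<n$, the element $\gamma_i$ has degree $d$ and weight $>d$, so it maps to zero. Hence $\gamma$ maps to $a^n\otimes\alpha'$.

As $d\ge2$, Corollary 3.3 shows that $C_{n+d}\,\gamma$ becomes a coboundary in the middle complex. By (1.1), $\varphi$ modulo $N$ kills the coboundaries of the right-hand complex. Thus $C_{n+d}\,\varphi_a(\alpha')\equiv0$ modulo $N$. Since $\varphi_a$ also kills the multiples of $\{a\}$, Proposition 4.5 gives
$$C_{n+d}\,(n+d)!\;\varphi_a\big(\mathrm{Nm}_{K_N|K}\{z_1,\dots,z_d\}\big)\equiv0\pmod N.$$

Because $\mathrm{cd}\,G\le d$, corestriction from an open subgroup is surjective on $H^d(-,\mathbb Z/N)$ [S, I.3.3]. By Fact 1.1, the norms above therefore generate $\mathrm K^{\rm M}_d(K)/N$. So $C_{n+d}\,(n+d)!\,\varphi_a$ is divisible by $N$. The constant does not depend on $N$, whence $\varphi_a=0$. This proves $\mathrm{cd}\,H\le d-1$.

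The fixed field of $H$ again has characteristic $p$ and contains $\mu_{\ell^\infty}$, and its pro-$\ell$ Galois group is $H$. So the argument can be repeated. After $d-1$ steps the cohomological dimension is at most $1$, and a pro-$\ell$ group with this property is free [S, I.4.2].

Finally, a function field of transcendence degree $d$ over an algebraically closed field has $\mathrm{cd}\,G^\ell_K\le d$, by [S, II.4.2] and the norm residue theorem. This gives assertions (1) and (2). ∎
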